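\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dlog}{\operatorname{dlog}}

\title[Sharp asymptotics in the GHR problem]{Sharp asymptotics in the Gr\"unbaum--Hadwiger--Ramos problem for mass assignments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $2\le k\le\ell\le d$. We prove that any $j$ mass assignments on the Grassmann manifold $G_\ell(\R^d)$ are equiparted by $k$ hyperplanes in some subspace $L\in G_\ell(\R^d)$ once $d\ge\frac{2^k-1}{k}j+O_k(\log j)$. The leading term is the lower bound of Avis and Ramos, and we show that the order of the error term is optimal for every $k$. Both results are new already for ordinary masses. For two hyperplanes and all large $j$, we express the exact threshold for ordinary masses through the embedding dimensions of real projective spaces.
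\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Blagojevi\'c, Calles Loperena, Crabb \& Dimitrijevi\'c Blagojevi\'c \cite{BCCD} gave a bound on the dimension that guarantees a hyperplane equipartition of mass assignments. Here we replace it by an asymptotically optimal one. We begin with the terminology.

\medskip
By a \emph{mass} on a Euclidean space we mean a non-zero finite Borel measure for which all affine hyperplanes are null sets. A \emph{mass assignment} $\mu$ on $G_\ell(\R^d)$ is a weakly continuous family of masses $\mu^L$ on the $\ell$-dimensional linear subspaces $L\subseteq\R^d$. We say that $k$ affine hyperplanes \emph{equipart} a mass if their $2^k$ orthants have equal measure. Throughout, $k\ge2$, $[k]=\{1,\dots,k\}$, and
\[
N:=2^k-1 .
\]

\subsection{The Gr\"unbaum--Hadwiger--Ramos problem for masses}
Let $\Delta(j,k)$ be the least $d$ such that any $j$ masses in $\R^d$ have a common equipartition by $k$ hyperplanes. The classical estimates are
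\begin{equation}\label{eq:classical}
\tfrac{N}{k}\,j\ \le\ \Delta(j,k)\ \le\ j+(2^{k-1}-1)2^{\lfloor\log_2j\rfloor}.
\end{equation}
The lower bound is due to Avis \cite{Avis} and Ramos \cite{Ramos}, and the upper bound to Mani-Levitska, Vre\'cica \& \v{Z}ivaljevi\'c \cite{MVZ}. The upper bound always exceeds $(2^{k-2}+\frac12)j$. Kliem \cite{Kliem} lowered it to this value when $j\ge2$ is a power of two.

Ramos conjectured that $\Delta(j,k)=\lceil Nj/k\rceil$. This holds for $k=2$ when $j$ is within one of a power of two \cite{BFHZ}. It was recently disproved by Sober\'on \cite{Soberon}, who showed that $\Delta(1,4)=5$. Frick \cite{Frick} then showed that $\Delta(4n-2,2)\ge6n-2$ for $n\ge2$. These lower bounds exceed the conjectured value by one.

\subsection{The Gr\"unbaum--Hadwiger--Ramos problem for mass assignments}
Following \cite{BCCD}, call $(d,\ell,k,j)$ \emph{admissible} if for any $j$ mass assignments $\mu_1,\dots,\mu_j$ on $G_\ell(\R^d)$ there are a subspace $L$ and $k$ hyperplanes in $L$ that equipart $\mu_1^L,\dots,\mu_j^L$. The case of one hyperplane was settled by Schnider \cite{Schnider}. Projecting masses in $\R^d$ orthogonally to each $L$ shows that
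\begin{equation}\label{eq:projection}
(d,\ell,k,j)\text{ admissible}\quad\Longrightarrow\quad d\ge\Delta(j,k)\ge\tfrac Nk\,j .
\end{equation}
By \cite[Thm.\,1.4]{BCCD}, a tuple with $k\le\ell\le d$ is admissible when $d$ is at least the upper bound in \eqref{eq:classical}. Blagojevi\'c \& Crabb \cite{BC} extended this to other vector bundles, with the same bound for Grassmann manifolds. Our main result is the following.

\begin{theorem}\label{thm:upper}
Let $2\le k\le\ell\le d$ and $j\ge1$. If
\[
d\ \ge\ \frac{2^k-1}{k}\Big(j+500k^2\big(k^2+\lceil\log_2j\rceil\big)\Big),
\]
then $(d,\ell,k,j)$ is admissible. The hyperplanes can be chosen pairwise orthogonal and through the origin of $L$.
\end{theorem}

The logarithm cannot be replaced by a function of smaller order.

\begin{theorem}\label{thm:lower}
For every $k\ge2$ there is a constant $c_k>0$ such that, for infinitely many $j$, no tuple $(d,\ell,k,j)$ with $d\le\frac{2^k-1}{k}j+c_k\log_2j$ is admissible.
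\end{theorem}

Taking $\ell=d$, we see that the Ramos conjecture is asymptotically true for every $k\ge2$, and also that it fails for every $k\ge2$ by an unbounded amount.

\begin{corollary}
For every $k\ge2$,
\[
\lim_{j\to\infty}\frac{\Delta(j,k)}{j}=\frac{2^k-1}{k}
\qquad\text{and}\qquad
0<\limsup_{j\to\infty}\frac{\Delta(j,k)-\frac{2^k-1}{k}j}{\log_2j}<\infty .
\]
\end{corollary}

For two hyperplanes the error term can be identified exactly.

\begin{theorem}\label{thm:two}
Let $j\le d\le\frac{13}{8}(j-2)$. The following are equivalent:
\begin{enumerate}
\item[(a)] $(d,2,2,j)$ is admissible;
\item[(b)] $\Delta(j,2)\le d$;
\item[(c)] $\RP^{d-j}$ has no smooth embedding in $\R^{j-1}$.
\end{enumerate}
Consequently, for all sufficiently large $j$,
\[
\Delta(j,2)=j+\min\{n:\RP^n\text{ has no smooth embedding in }\R^{j-1}\}.
\]
\end{theorem}

The closest earlier result is Frick's formula \cite{Frick} for the threshold for Gaussian masses, in which nonsingular symmetric bilinear maps take the place of embeddings.

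\medskip
Table \ref{table} compares the leading terms. We have not optimized the constant in Theorem \ref{thm:upper}, and for small $j$ the earlier bound is better. We do not determine the exact thresholds for $k\ge3$, nor their growth for fixed $j$ and $k\to\infty$.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
$k$ & \cite[Thm.\,1.4]{BCCD} & Theorem \ref{thm:upper} and the lower bound\\
\hline
$2$ & between $3/2$ and $2$ & $3/2$\\
$3$ & between $5/2$ and $4$ & $7/3$\\
$4$ & between $9/2$ and $8$ & $15/4$\\
$10$ & between $256.5$ and $512$ & $102.3$\\
\hline
\end{tabular}
\medskip
\caption{The ratio $d/j$ in the bounds as $j\to\infty$.}\label{table}
\end{table}

Section \ref{sec:scheme} relates the problem, in both directions, to the existence of equivariant maps. Section \ref{sec:euler} studies the Euler class that obstructs these maps. Near the lower bound this class usually vanishes in mod $2$ cohomology, so we detect it in Morava $E$-theory of height $k$. The theorems are deduced in Section \ref{sec:proofs}.

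\section{From the partition problem to a Borsuk--Ulam type question, and back}\label{sec:scheme}

\subsection{The test space and the test map}
Let $V=(\Z/2)^k$, and let $G=V\rtimes\mathfrak S_k$ be the group of signed permutations. It acts on $k$-tuples of vectors, and freely on the Stiefel manifold $\St_k(\R^d)$ of orthonormal $k$-frames.

Let $U\cong\R^N$ have coordinates indexed by the non-empty sets $S\subseteq[k]$. Permutations permute the coordinates, and the $i$th sign change negates those with $i\in S$. Thus $U\oplus\R$ is the permutation representation of $G$ on the vertices of the cube $[-1,1]^k$. For a measure or an integrable density $\mu$, and unit vectors $v=(v_1,\dots,v_k)$, define $T_\mu(v)\in U$ by
\[
T_\mu(v)_S=\int\prod_{i\in S}\sgn\langle v_i,x\rangle\,\dd\mu(x).
\]
The map $T_\mu$ is $G$-equivariant. The hyperplanes $v_1^\perp,\dots,v_k^\perp$ equipart a mass $\mu$ exactly when $T_\mu(v)=0$.

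\subsection{The configuration space}
Put $X_n=(S^{2n-1})^k/V=(\RP^{2n-1})^k$. We use the same symbol for a representation and its associated vector bundles, and we view $U^{\oplus2h}$ as the complex bundle $(U\otimes\C)^{\oplus h}$.

\begin{proposition}\label{prop:scheme}
Let $k\le\ell\le d$, $2h\ge j+1$ and $d\ge2n+k$. Suppose that the Euler class of $U^{\oplus2h}$ over $X_n$ is non-zero in some complex oriented cohomology theory. Then $(d,\ell,k,j)$ is admissible, with pairwise orthogonal linear hyperplanes.
\end{proposition}

\begin{proof}
Let $o(v)\in U$ have the coordinate $\langle v_a,v_b\rangle$ at each pair $\{a,b\}$, and zero elsewhere. Suppose that $\mu_1,\dots,\mu_j$ have no equipartition of the stated kind. Then
\[
(L,v)\longmapsto\big(o(v),T_{\mu_1^L}(v),\dots,T_{\mu_j^L}(v)\big)\in U^{\oplus(j+1)}\subseteq U^{\oplus2h}
\]
is a nowhere zero $V$-equivariant map on the space of pairs $(L,v)$ with unit vectors $v_i\in L$. It is continuous because hyperplanes are null sets.

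Let $\ell<2k$. Choose $W\subseteq\R^d$ of dimension $\ell-k$ and a subspace $\R^{2n}\subseteq W^\perp$. For $v\in\St_k(\R^{2n})=o^{-1}(0)$ put $L=\operatorname{span}(v)\oplus W$. Extend the last $j$ components equivariantly from $o^{-1}(0)$ to $(S^{2n-1})^k$. Together with $o$ they form a nowhere zero section over $X_n$, a contradiction.

Let $\ell\ge2k$. Put $w=\lfloor\ell/2\rfloor-k$, $p=\lfloor(d-\ell)/2\rfloor+k$ and $\epsilon=\ell-2\lfloor\ell/2\rfloor$. Choose an orthogonal sum $\C^p\oplus\C^w\oplus\R^\epsilon\subseteq\R^d$, and note that $n':=p+w\ge n$. Consider the complex manifold whose points are a complex $k$-plane $L'\subseteq\C^p$ together with $k$ complex lines in $L'\oplus\C^w$. Its projection to $(\C\mathrm P^{n'-1})^k$ is an isomorphism over the open set where the lines have independent projections to $\C^p$.

Pull this map back along the submersion $X_{n'}\to(\C\mathrm P^{n'-1})^k$. We obtain a complex oriented map $\pi\colon\widetilde X\to X_{n'}$ of closed manifolds of the same dimension. The class $\pi_!(1)$ restricts to $1$ at a generic point, so it is a unit. Since $\pi_!\pi^*z=z\,\pi_!(1)$, the map $\pi^*$ is injective. Hence the Euler class is non-zero over $\widetilde X$. But taking $L=L'\oplus\C^w\oplus\R^\epsilon$ gives a nowhere zero section over $\widetilde X$, again a contradiction.
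\end{proof}

\subsection{From equivariant maps to masses}
We now show that, near the lower bound, every equivariant map without zeros yields a counterexample. As in \cite{Soberon,Frick}, we use rotational symmetry to force the normals to be orthonormal.

\begin{theorem}\label{thm:realize}
Let $k\le d\le\big(\frac Nk+\frac1{2k^2}\big)(m-1)$. If there is a $G$-equivariant map $\St_k(\R^d)\to U^{\oplus m}\setminus\{0\}$, then $\Delta(m+1,k)>d$.
\end{theorem}

Let $\mathcal S$ be the space of real Schwartz functions on $\R^d$. For $\varphi\in\mathcal S$ the map $T_\varphi$ is smooth on $\St_k(\R^d)$, since rotating the frame amounts to rotating $\varphi$. Call a closed invariant set $Z\subseteq\St_k(\R^d)$ \emph{separated} if any two frames in different orbits of $Z$ span subspaces that meet only in $0$.

\begin{lemma}\label{lem:dense}
If $Z$ is separated, then every continuous equivariant map $\sigma\colon Z\to U$ is a uniform limit of maps $T_\varphi|_Z$ with $\varphi\in\mathcal S$.
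\end{lemma}

\begin{proof}
Let $C_s\subseteq\R^d$ be the closed set swept out by the spans of $s$ vectors of a frame in $Z$. Fix $1\le s\le k$. Let $\psi$ be smooth with compact support disjoint from $C_{s-1}$, and let $\varphi(x)=\int\psi(\xi)e^{\mathrm i\langle\xi,x\rangle}\dd\xi$. The Fourier transform of the sign function is a multiple of $1/t$. So for $v\in Z$ we have $T_\varphi(v)_S=0$ when $|S|<s$, and
\[
T_\varphi(v)_S=\gamma_s\int_{\R^S}\psi\Big(\sum_{i\in S}t_iv_i\Big)\prod_{i\in S}\frac{\dd t_i}{t_i}\qquad\text{when }|S|=s,
\]
with a constant $\gamma_s\ne0$.

Choose an odd continuous function $\kappa$ with compact support in $\R\setminus\{0\}$ and $\int\kappa(t)\,\dd t/t=1$. Since $Z$ is separated and $\sigma$ is equivariant, the rule
\[
\sum_{i\in S}t_iv_i\longmapsto\gamma_s^{-1}\sigma(v)_S\prod_{i\in S}\kappa(t_i)\qquad(v\in Z,\ |S|=s)
\]
defines a continuous function on $C_s$ with compact support disjoint from $C_{s-1}$. Extend it to $\R^d$, and approximate it uniformly by smooth functions $\psi$ supported in a fixed compact set disjoint from $C_{s-1}$. Then $T_{\operatorname{Re}\varphi}$ approximates the coordinates of $\sigma$ with $|S|=s$, and vanishes in those with $|S|<s$. Do this for $s=1,\dots,k$ in turn, each time for the remaining error.
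\end{proof}

\begin{lemma}\label{lem:generic}
Let $d$ and $m$ be as in Theorem \ref{thm:realize}, and let $\sigma_1,\dots,\sigma_{m-1}\colon\St_k(\R^d)\to U$ be smooth and equivariant. For a dense set of $(\varphi_a)\in\mathcal S^{m-1}$, the common zero set of the maps $\sigma_a+T_{\varphi_a}$ is separated.
\end{lemma}

\begin{proof}
Let $v,v'$ be frames that have exactly $c<k$ of their coordinate lines in common. Take all $N$ coordinates of $T_\varphi(v)$, and those coordinates of $T_\varphi(v')$ that involve a vector off the common lines. These $2N-2^c+1$ functionals of $\varphi$ are linearly independent. Indeed, suppose that a function of the signs $\sgn\langle v_i',x\rangle$ equals a function of the signs $\sgn\langle v_i,x\rangle$ almost everywhere. It cannot jump across a hyperplane that belongs to $v'$ only, so it depends only on the $c$ common signs.

For $1\le c<k$, such pairs $(v,v')$ form finitely many manifolds of dimension less than $(2k-c)d$. Since $cN-k(2^c-1)\ge1$, the hypothesis on $d$ gives
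\begin{equation}\label{eq:count}
(2k-c)d\le(2N-2^c+1)(m-1).
\end{equation}
For $c=0$ we only need the pairs whose spans meet non-trivially. They are parametrized by the manifold of $(v,v',t,t')$ with $t,t'\in S^{k-1}$ and $\sum t_iv_i=\sum t_i'v_i'$. Its dimension is at most
\[
k(d-1)+2(k-1)+(k-1)(d-2)<(2k-1)d<2N(m-1),
\]
where the last step is \eqref{eq:count} for $c=1$.

So on each of these manifolds, requiring $v$ and $v'$ to be common zeros imposes more independent equations than the dimension. For each compact subset, the tuples $(\varphi_a)$ with no solution in it form an open set. This set is dense, by Sard's theorem applied to a finite-dimensional space of perturbations. Baire's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
We may assume that the given map $(\sigma_1,\dots,\sigma_m)$ is smooth. We replace its components one at a time. At step $a$, add small maps $T_\varphi$ to the components other than $\sigma_a$, so that their common zero set $Z$ is separated and the whole map still has no zero. Then $\sigma_a$ has no zero on $Z$. By Lemma \ref{lem:dense} we can replace it by a map $T_\varphi$ with no zero on $Z$. Components that already have the form $T_\varphi$ keep that form. After $m$ steps we have a nowhere zero map $(T_{\varphi_1},\dots,T_{\varphi_m})$.

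Let $\varrho(x)=(1+|x|)^{-d-1}$. For small $\delta>0$ the densities $\varrho,\varrho+\delta\varphi_1,\dots,\varrho+\delta\varphi_m$ are positive. Hyperplanes that equipart $\varrho$ pass through the origin and are pairwise orthogonal. If they equiparted the other $m$ masses too, their normals would be a common zero of the maps $T_{\varphi_a}$.
\end{proof}

\section{The Euler class of the test space}\label{sec:euler}

Write $x_S=\sum_{i\in S}x_i$ and
\[
f=\prod_{\emptyset\ne S\subseteq[k]}x_S\ \in\ \Z[x_1,\dots,x_k].
\]
Modulo $2$ this is the Euler class of $U$ over $\B V$, the Dickson polynomial used in \cite{BCCD}. We need information about its powers modulo higher powers of $2$.

\subsection{The coefficients of the powers of $f$}

\begin{proposition}\label{prop:coeff}
Let $h\ge1$ and $\tau\ge k^2+\log_2h$ be integers, and let $M=18k^2\tau$. If $n\ge\frac Nk(h+k)$, then $f^h\notin\langle x_1^n,\dots,x_k^n,2^M\rangle$.
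\end{proposition}

We shall see that a gap among the coefficients would make a constant class exact in a relative de Rham complex, and that the action of Frobenius forbids this. The first idea is modelled on the proofs of vanishing theorems by Esnault \& Viehweg \cite{EV}. The second comes from $p$-adic cohomology \cite{MW}. No results of these theories are needed.

\subsubsection{Differential forms}
Let $\Lambda=\Z/2^M$ and $A=\Lambda[x_1,\dots,x_k][1/f]$. Let $\Omega^q$ consist of the forms $\sum_{|I|=q}g_I\dlog x^I$, where $\dlog x^I=\bigwedge_{i\in I}\dd x_i/x_i$ and each $g_I\in A$ is homogeneous of degree $0$. An element $g\in A$ has \emph{size at most $B$} if $f^Bg$ is a polynomial. The size of a form is the largest size of its coefficients. The differential $\dd$ raises the size by at most one.

Let $\Phi$ be the substitution $x_i\mapsto x_i^2$, with $\Phi(\dlog x_i)=2\dlog x_i$. We have $\Phi(x_S)=x_S^2(1+2u_S)$, where $x_S^2u_S$ is a polynomial. So $\Phi$ is defined on $A$ and is a chain map of $\Omega^\bullet$. Expanding $(1+2u_S)^{-B}$ shows that it takes size $B$ to size at most $2B+2M$.

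The first part of the next lemma is a quantitative form of Brieskorn's lemma \cite{Brieskorn}.

\begin{lemma}\label{lem:log}
Let $B\ge\max\{M,3\}$, and let $Q\ge6^kNB$ be a power of two. Let $\omega\in\Omega^q$ be closed and of size at most $B$.
\begin{enumerate}
\item[(a)] $Q^{2k}\omega=\dd\theta+\lambda$, where $\theta$ has size at most $6^kB$ and $\lambda$ is a $\Lambda$-linear combination of products of $q$ forms $\dlog x_S=\dd x_S/x_S$. For $q=0$ this says that $Q^{2k}\omega\in\Lambda$.
\item[(b)] $Q^{2k}(\Phi-2^q)\omega=\dd\theta'$, where $\theta'$ has size at most $4\cdot6^kB$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use induction on the number of variables, the case of no variables being trivial. Put $t=x_k$, and let $A'$ be the analogue of $A$ in $x_1,\dots,x_{k-1}$. In this part $S,S'$ are subsets of $[k-1]$, possibly empty. For $S\ne S'$ we have $x_S-x_{S'}\equiv x_{S\triangle S'}\pmod2$. Hence this difference is a unit of $A'$, and its $(-i)$th power has a pole of order at most $i+M$ along $x_{S\triangle S'}$.

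By partial fractions, $A$ is therefore a free $A'$-module on the elements $t^i$ for $i\ge0$ and $(t+x_S)^{-i}$ for $i\ge1$. For an element of size at most $B'$ and degree at most $0$, only exponents $i\le NB'$ occur. Its coefficients have size at most $3B'+M$. Indeed, the Taylor expansion at $t=-x_S$ introduces each denominator $x_{S'}-x_S$ to a power at most $2B'$, and distinct $S'$ give distinct $S\triangle S'$.

Write $\omega=\dd t\wedge\omega_1+\omega_0$ with $\omega_0,\omega_1$ free of $\dd t$. The coefficients of $\omega_1$ have degree $-1$ and size at most $B+1$. Every positive integer up to $Q$ divides $Q$ in $\Lambda$. Termwise integration thus gives
\[
Q\omega_1=\partial_t\theta_0+Q\sum_S\frac{\omega_S}{t+x_S},
\]
where $\theta_0$ and the $\omega_S$ have degree $0$ and size at most $5B$, and the $\omega_S$ are forms over $A'$. The form
\[
\omega'=Q\omega-\dd\theta_0-Q\sum_S\dlog(t+x_S)\wedge\omega_S
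\]
is free of $\dd t$ and has size at most $6B$. It satisfies $\dd\omega'=Q\sum_S\dlog(t+x_S)\wedge\dd\omega_S$. Comparing the terms with $\dd t$ gives $\partial_t\omega'=Q\sum_S\dd\omega_S/(t+x_S)$.

A derivative has no terms $(t+x_S)^{-1}$. So $Q\,\dd\omega_S=0$, and then $\dd\omega'=0$ and $\partial_t\omega'=0$. As $6NB\le Q$, the last equation shows that $Q\omega'$ is a form over $A'$. Now apply the induction hypothesis, with $6B$ in place of $B$, to the closed forms $Q\omega'$ and $Q\omega_S$.

(b) Put $\nu_S=\sum_{i\ge1}(-1)^{i-1}(2^i/i)u_S^i$. The terms with $i\ge2M$ vanish over $\Lambda$, so $\nu_S$ has a pole only along $x_S$, of order at most $4M$. We have $\Phi(\dlog x_S)=2\dlog x_S+\dd\nu_S$. Hence $\Phi-2^q$ takes a product of $q$ distinct forms $\dlog x_S$ to the differential of a form of size at most $4M+1$. Combine this with (a).
\end{proof}

\subsubsection{Restriction to faces}
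For $a\in\R^k$ write $a(S)=\sum_{i\in S}a_i$, and put $n_S=2^{|S|}-1$. The exponents of the monomials of $f$ lie in
\[
P=\{a\in\R^k:\ a([k])=N,\ a(S)\ge n_S\text{ for all }S\}.
\]
This is the $(k-1)$-dimensional permutohedron whose vertices are the permutations of $(1,2,\dots,2^{k-1})$. It has a facet $P_S=\{a\in P:a(S)=n_S\}$ for each $\emptyset\ne S\subsetneq[k]$. The facets containing a face $\sigma$ correspond to a chain $S_1\subset\dots\subset S_c$, with $c\le k-1$.

Given $\sigma$, assign to $x^a$ the weight $(a(S_1),\dots,a(S_c))$. The weights of the variables are totally ordered. For $\emptyset\ne T\subseteq[k]$, let $T'\subseteq T$ index the variables of least weight, and expand $1/x_T$ as a geometric series in $x_{T\setminus T'}/x_{T'}$. This writes each $g\in A$ as a formal sum of weight-homogeneous elements of $A$. Let $r_\sigma g$ be the term of weight zero, and apply $r_\sigma$ to forms coefficientwise. Then:
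\begin{enumerate}
\item[(R1)] $r_\sigma$ fixes constants and commutes with $\dd$ and $\Phi$;
\item[(R2)] $r_{\sigma'}r_\sigma=r_{\sigma'}$ for $\sigma'\subseteq\sigma$;
\item[(R3)] $r_\sigma(x^a/f^B)=0$ if $a(S)>Bn_S$ for some $S$ with $\sigma\subseteq P_S$;
\item[(R4)] $r_\sigma$ multiplies the size by at most $kN$.
\end{enumerate}
For (R1) and (R2), expand at a vertex of the smaller face. This embeds the degree zero part of $A$ in a ring of Laurent series in $x$, where $r_\sigma$ keeps exactly the monomials with $a(S_1)=\dots=a(S_c)=0$. In (R3), one coordinate of the weight is positive on every term. For (R4), take an element of size $B$. The sum of the coordinates of the weight starts at no less than $-cNB$, and each factor $x_{T\setminus T'}/x_{T'}$ raises it. So the terms of weight zero have at most $NB+cNB$ linear forms in the denominator.

\subsubsection{Proof of Proposition \ref{prop:coeff}}
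Let $b=\frac Nk(h+k)(1,\dots,1)\in(h+k)P$. All coordinates of a point of $b-kP$ are smaller than $n$. It is therefore enough to refute the assumption
\begin{equation}\label{eq:gap}
\text{the coefficient of $x^a$ in $f^h$ vanishes in $\Lambda$ for all }a\in b-kP .
\end{equation}

\emph{Step 1: a double complex.} For $0\le q\le k-1$ consider the \emph{monomial forms} $x^af^{-h-q}\dlog x^I\in\Omega^q$ with $a\in\Z_{\ge0}^k$. They are linearly independent. Attach to such a form the point $y=(b-a)/(k-q)$, which lies in the affine hull of $P$. Call the form \emph{$S$-large} if $y(S)<n_S$, that is, if
\[
a(S)>b(S)-(k-q)n_S .
\]
For $q\le k-2$, its differential is a combination of monomial forms with exponents in $a+P$. So $\dd$ takes $S$-large forms to combinations of $S$-large forms.

Let $P(y)$ be the union of the facets $P_S$ with $y(S)<n_S$. It is empty if $y\in P$. Otherwise it is the part of $P$ visible from $y$. It is then contractible, since radial projection from $y$ maps it homeomorphically onto a convex set.

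Let $K^q_\bullet$ be the direct sum of the cellular chain complexes $C_\bullet(P,P(y);\Lambda)$ over all monomial $q$-forms. Thus $K^q_p$ is generated by symbols $\omega[\sigma]$ with $\dim\sigma=p$, where $\omega[\sigma]=0$ if $\omega$ is $S$-large and $\sigma\subseteq P_S$. The differential $\dd$ is a chain map $K^q_\bullet\to K^{q+1}_\bullet$. The homology of $K^q_\bullet$ vanishes in positive degrees. In degree $0$ it is free on the monomial forms with $y\in P$.

Fix a vertex $v$ of $P$. Write $1=f^h/f^h$ as a combination of monomial forms. By \eqref{eq:gap}, we have $1[v]=\partial\eta_0$ for some $\eta_0\in K^0_1$. Then $\dd\eta_0$ is a cycle, hence a boundary $\partial\eta_1$, and so on. Since there are no cells of dimension $k$, we obtain $\eta_q\in K^q_{q+1}$ with
\begin{equation}\label{eq:zigzag}
\partial\eta_0=\gamma[v],\qquad \dd\eta_q=\partial\eta_{q+1}\quad(0\le q<p),\qquad \dd\eta_p=0,
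\end{equation}
where $p=k-2$ and $\gamma=1$.

\emph{Step 2: Frobenius.} Consider the double complex $\bigoplus_\sigma\Omega^\bullet[\sigma]$ with boundary
\[
\partial(\omega[\sigma])=\sum_{\sigma'}[\sigma:\sigma']\,(r_{\sigma'}\omega)[\sigma'],
\]
where $[\sigma:\sigma']$ are the incidence numbers. By (R1) and (R2), $\partial^2=0$ and $\partial$ commutes with $\dd$ and $\Phi$. Since $b(S)\ge(h+k)n_S$, an $S$-large form has $a(S)>(h+q)n_S$. By (R3), $\omega[\sigma]\mapsto(r_\sigma\omega)[\sigma]$ is a well-defined map from $K$ to this double complex. So \eqref{eq:zigzag} has a solution here, of size at most $B_0=kN(h+k)+M$.

Put $Q=2^{9\tau}$. As $\tau\ge4$, we have $B_0\le2^{2\tau}+18\tau^2\le2^{3\tau}$. Lemma \ref{lem:log} therefore applies for all $B$ with $B_0\le B\le64^{k(k-2)}B_0$.

Suppose that we have a solution of \eqref{eq:zigzag} with $p\ge1$, and put $\Psi=Q^{2k}(\Phi-2^p)$. By Lemma \ref{lem:log}(b), $\Psi\eta_p=\dd\theta$ for some chain $\theta$. Then
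\[
\Psi\eta_0,\ \dots,\ \Psi\eta_{p-2},\ \Psi\eta_{p-1}-\partial\theta
\]
solves \eqref{eq:zigzag} with $p-1$ in place of $p$ and $Q^{2k}(1-2^p)\gamma$ in place of $\gamma$. The bound on the size grows by a factor at most $4\cdot6^kkN\le64^k$.

After $k-2$ such steps we have $\dd\eta_0=0$ and $\partial\eta_0=\gamma[v]$, where $\gamma$ is an odd multiple of $Q^{2k(k-2)}$. By Lemma \ref{lem:log}(a), $Q^{2k}\eta_0$ is an ordinary $1$-chain with coefficients in $\Lambda$. The coefficients of its boundary sum to zero. Hence $Q^{2k(k-1)}=2^{18k(k-1)\tau}$ vanishes in $\Lambda$, which contradicts $M=18k^2\tau$. \qed

\subsubsection{Exponents with a gap}
For special exponents, all coefficients near the centre are highly divisible by $2$.

\begin{lemma}\label{lem:gap}
Let $c$ be an integer with $2^c>2kN$, let $M\ge1$, and let $h=\sum_{i=M+1}^{3M}2^{ci}$. Then $f^h\in\langle x_1^n,\dots,x_k^n,2^M\rangle$ for $n=\lceil\frac Nkh+2^M/k^2\rceil$.
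\end{lemma}

\begin{proof}
Choose one term from each factor $f^{2^{ci}}$, and suppose that the coefficient of their product $x^a$ is not divisible by $2^M$. Let $\beta_i$ be the exponent of $x_1$ in the $i$th term. Let $v_i\ge0$ be least with $2^{ci-v_i}\mid\beta_i$. Since $\partial f^{2^{ci}}/\partial x_1\equiv0\pmod{2^{ci}}$, the coefficient of this term is divisible by $2^{v_i}$. So $\sum v_i<M$.

The intervals $[l-v_l,l]$ with $v_l\ge1$ cover fewer than $2M$ integers. Choose an index $i$ outside them. Then $v_i=0$, and $cl-v_l\ge c(i+1)$ for all $l>i$.

Put $\delta_l=k\beta_l-N2^{cl}$, so that $|\delta_l|\le kN2^{cl}$. For $l>i$ the number $\delta_l$ is divisible by $2^{c(i+1)}$. The number $\delta_i$ is a non-zero multiple of $2^{ci}$, because no $k\ge2$ divides $2^k-1$. Also $\sum_{l<i}|\delta_l|\le2^{ci-1}$. Hence $ka_1-Nh=\sum\delta_l$ is congruent modulo $2^{c(i+1)}$ to a number whose absolute value lies between $2^{ci-1}$ and $2^{c(i+1)-1}$. It follows that $|ka_1-Nh|\ge2^{ci-1}\ge2^M$. The $k$ numbers $ka_s-Nh$ sum to zero, so one of them is at least $2^M/k$. For that index, $a_s\ge n$.
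\end{proof}

\subsection{Non-vanishing of the Euler class}
Let $E$ be Morava $E$-theory of height $k$ over $\F_2$. It is an even periodic commutative ring spectrum \cite{GH} with $E^0=\Z_2[[u_1,\dots,u_{k-1}]]$, where $\Z_2$ denotes the $2$-adic integers. We use the $2$-typical formal group law $F$ given by $v_i\mapsto u_i$ for $0<i<k$, $v_k\mapsto1$, and $v_i\mapsto0$ for $i>k$. The use of such theories on a product of two projective spaces goes back to the non-immersion theorems of Astey \cite{Astey} and Davis \cite{Davis}.

\begin{proposition}\label{prop:nonzero}
Let $h,M,n\ge1$. If $f^{h+3M}\notin\langle x_1^n,\dots,x_k^n,2^M\rangle$, then the Euler class of $U^{\oplus2h}$ in $E^0(X_n)$ is non-zero.
\end{proposition}

\begin{proof}
Let $\mathbb T=(S^1)^k\supset V$. Then $E^0(\B\mathbb T)=E^0[[x_1,\dots,x_k]]$, where $x_i$ is the Euler class of the $i$th standard line bundle $\lambda_i$. Let $x_S^F$ be the formal sum of the $x_i$ with $i\in S$. The Euler class of $U\otimes\C$ is the image of $\varepsilon=\prod_{S\ne\emptyset}x_S^F$.

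\emph{Step 1: level structures.} Let $J_0$ be the ideal generated by the coefficients of the remainder of the $2$-series $[2](t)$ on division by $\prod_{S\subseteq[k]}(t-x_S^F)$. It contains each $[2](x_i)$. By Drinfeld's theorem \cite[Prop.\,4.3]{Drinfeld}, $D=E^0[[x]]/J_0$ is a regular local ring of dimension $k$ with maximal ideal $\mathfrak m=\langle x_1,\dots,x_k\rangle$. These properties may be checked after an unramified extension of $\Z_2$, so the choice of residue field is immaterial.

Since $F$ has height $k$, the quotient in this division is a unit of $D[[t]]$. Comparing the coefficients of $t$ shows that $2$ is a unit multiple of $\varepsilon$ in $D$. The residue field is $\F_2$, so $2\equiv f\pmod{\mathfrak m^{N+1}}$.

Grade by $\Z/N$, with $\deg x_i=\deg t=1$ and $\deg u_i=1-2^i$. The law $F$ is homogeneous, and hence so is $J_0$. Thus the surjection $\Z_2[[x]]\to D$ is graded. It follows that $2=g$ in $D$ for a series
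\[
g=f+g_2+g_3+\cdots\ \in\Z_2[[x]],
\]
where $g_s$ is a homogeneous polynomial of ordinary degree $sN$. The ring $\Z_2[[x]]/\langle2-g\rangle$ is a regular local ring of dimension $k$ that maps onto $D$. So it equals $D$.

\emph{Step 2: $\varepsilon^h\notin J:=J_0+\langle x_1^n,\dots,x_k^n\rangle$.} Otherwise $2^h$ is divisible by $2-g$ in the torsion-free graded ring $H=\Z_2[x]/\langle x_1^n,\dots,x_k^n\rangle$. This means that the finite sum $2^{h-1}\sum_s(g/2)^s$ lies in $H$. Take its component of degree $iN$, where $i=h+M-1$. We get
\[
\sum_{r=0}^i2^r(g^{i-r})_{iN}\in2^MH .
\]
The term with $r=0$ is $f^i$. In a product contributing to $(g^{i-r})_{iN}$, at most $r$ factors differ from $f$. Therefore
\[
f^i\in2^MH+\sum_{r=1}^{M-1}2^rf^{\max\{i-2r,0\}}H .
\]
Multiply by $2^sf^{2(M-s)}$. Descending induction on $s=M,\dots,0$ gives $2^sf^{i+2(M-s)}\in2^MH$. For $s=0$ this contradicts the hypothesis.

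\emph{Step 3: the kernel of $E^0(\B\mathbb T)\to E^0(X_n)$ lies in $J$.} Both $E^0[[x]]$ and $D$ are regular local rings, and $x_1^n,\dots,x_k^n$ is a regular sequence in $D$. So $J$ is generated by a regular sequence $a_1,\dots,a_{2k}$. Over the commutative ring spectrum $\mathcal E=E^{\B\mathbb T}$ form the module
\[
\mathcal K=\mathcal E/a_1\wedge_{\mathcal E}\dots\wedge_{\mathcal E}\mathcal E/a_{2k},\qquad\text{so that}\qquad\pi_0\mathcal K=E^0[[x]]/J .
\]
Since $\pi_1(\mathcal E/a_i)=0$, a module endomorphism of $\mathcal E/a_i$ is determined up to homotopy by its value on $1$. Hence $a_i$ acts as zero on $\mathcal E/a_i$. So every element of $J$ acts as zero on $\mathcal K$, and on its smash product with any module.

Up to homotopy, $X_n$ is the fibre product over $\B\mathbb T$ of the $2k$ sphere bundles $S(\lambda_i^{\oplus n})$ and $S(\lambda_i^{\otimes2})$. Their Euler classes $x_i^n$ and $[2](x_i)$ lie in $J$. Let $Y_s$ be the fibre product of the first $s$ of them. The Gysin sequence is a cofibre sequence of $\mathcal E$-modules
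\[
E^{Y_{s-1}}\longrightarrow E^{Y_{s-1}}\longrightarrow E^{Y_s},
\]
whose first map is multiplication by an element of $J$. After smashing with $\mathcal K$ this map is null, so the second is injective on homotopy groups. Thus $\pi_0\mathcal K\to\pi_0(\mathcal K\wedge_{\mathcal E}E^{X_n})$ is injective. An element of $\pi_0\mathcal E$ that vanishes in $E^0(X_n)$ therefore vanishes in $\pi_0\mathcal K$, as claimed.

By Steps 2 and 3, the image of $\varepsilon^h$ in $E^0(X_n)$ is non-zero.
\end{proof}

\subsection{Vanishing of the Euler class}
We use two published results. First, a vector bundle $\xi$ of rank $r$ over a closed manifold $Y$ with $\dim Y<2r-2$ has a nowhere zero section if and only if its stable cohomotopy Euler class vanishes \cite[\S2]{Crabb}. This class is a stable map $Y^{-\xi}\to S^0$. By duality it is the class of the zero manifold of a transverse section in the normal bordism group $\Omega_{\dim Y-r}(Y;\xi-TY)$; see \cite[Thm.\,3.7]{Koschorke}. Second, the classes in $H^*(\B G;\F_2)$ that vanish on all elementary abelian $2$-subgroups form a nilpotent ideal \cite[Thm.\,7.1]{Quillen}. Fix $\nu=\nu(k)$ such that the $\nu$th power of this ideal is zero.

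\begin{proposition}\label{prop:zero}
There is a constant $C=C(k)$ with the following property. For every sufficiently large integer $e$ there are an integer $m$ with $2^e\le m\le2^{Ce}$ and a $G$-equivariant map $\St_k(\R^d)\to U^{\oplus m}\setminus\{0\}$, where $d=\lfloor(Nm+e)/k\rfloor$.
\end{proposition}

\begin{proof}
Let $R$ be the Postnikov truncation of the $2$-local sphere spectrum in degrees at most $e$. It is a commutative ring spectrum. Let $2^a$ be the $2$-part of $|G|$, and put $M=a(e+1)$ and $Q=2^M$. The following hold over both $\B G$ and $\B V$.
\begin{enumerate}
\item[(i)] $Q$ kills every $R$-cohomology class of positive degree. Indeed, the Atiyah--Hirzebruch filtration has $e+1$ layers, each killed by $2^a$.
\item[(ii)] The sum of $Q$ copies of any real representation is $R$-orientable. The obstruction is additive and lies in the reduced cohomology represented by $\B GL_1(R)$. This group also has $e+1$ layers, each killed by $2^a$.
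\item[(iii)] If a class $z$ of positive degree vanishes in mod $2$ cohomology, then $z^M=0$. Indeed, $z^a$ vanishes in cohomology with coefficients in $\Z_{(2)}$, so it lifts to the connected cover of $R$. A product of $e+1$ such classes is zero.
\end{enumerate}
Let $\Gamma\in R^{QN}(\B G)$ be the Euler class of $U^{\oplus Q}$. Let $y_i\in R^Q(\B V)$ be the Euler class of $Q$ copies of the $i$th sign representation. Take $h$ and $n$ from Lemma \ref{lem:gap}, with $c$ fixed.

\emph{Step 1: the subgroup $V$.} The classes $\Gamma|_V$ and $f(y_1,\dots,y_k)$ both reduce to $f^Q\in H^*(\B V;\F_2)=\F_2[x_1,\dots,x_k]$. By (iii), $(\Gamma|_V)^{h+M}$ is divisible by $f(y)^h$. Lemma \ref{lem:gap} and (i) give
\begin{equation}\label{eq:V}
(\Gamma|_V)^{h+M}\in\langle y_1^n,\dots,y_k^n\rangle .
\end{equation}

\emph{Step 2: a power of $\Gamma$ is a transfer from $V$.} Put $\zeta=x_1^{k-1}x_2^{k-2}\cdots x_{k-1}\prod_{|S|\ne0,2}x_S$. By the Vandermonde identity, the sum of the $\mathfrak S_k$-translates of $\zeta$ is $f$ modulo $2$. So the mod $2$ reduction of $\Gamma-\tr_V^G\zeta(y)$ vanishes on $V$.

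It also vanishes on every elementary abelian $2$-subgroup $W\not\subseteq V$. For the transfer this follows from the double coset formula, since mod $2$ transfers from proper subgroups of $W$ are zero. For $\Gamma$ it suffices to show that $U^W\ne0$. If $U^W=0$, then $W$ is transitive on the vertices of the cube. Being diagonalizable, it then has order exactly $2^k$, is generated by reflections, and acts freely on the vertices. Every reflection in $G\setminus V$ fixes a vertex, so $W\subseteq V$, a contradiction.

By Quillen's theorem and (iii), $(\Gamma-\tr_V^G\zeta(y))^{\nu M}=0$. The image of the transfer is an ideal. Hence $\Gamma^{\nu M}=\tr_V^Gz$ for some $z\in R^*(\B V)$.

\emph{Step 3: the Stiefel manifold.} Put $m=Q(h+(\nu+1)M)$. Then $2^e\le m\le2^{Ce}$ for a suitable $C(k)$. For large $e$,
\[
kd\le Nm+e\le Q\,(Nh+2^M/k)\le kQn .
\]
So $d\le Qn$, and the $i$th vector of the frame is a nowhere zero section of $Qn$ copies of the $i$th sign representation. Thus $y_i^n$ vanishes on $\St_k(\R^d)/V$. By \eqref{eq:V}, the class $\Gamma^{m/Q}=\tr_V^G\big(z\,(\Gamma|_V)^{h+M}\big)$ vanishes on $Y=\St_k(\R^d)/G$.

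This class is the Euler class in $R$-cohomology of the bundle $\xi=U^{\oplus m}$. The Thom spectrum $Y^{-\xi}$ has dimension at most $e$. So its $2$-local stable cohomotopy in degree $0$ injects into its $R$-cohomology, and the stable cohomotopy Euler class of $\xi$ vanishes $2$-locally.

Let $p$ be an odd prime. A Sylow $p$-subgroup of $G$ is not transitive on the $2^k$ vertices, so it fixes a non-zero vector of $U$. The Euler class therefore vanishes on a covering of $Y$ of degree prime to $p$. By transfer, it vanishes $p$-locally. Hence it is zero. As $\dim Y<2Nm-2$, the bundle $\xi$ has a nowhere zero section.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:upper}}
Put $\tau_0=k^2+\lceil\log_2j\rceil\ge4$, $M=72k^2\tau_0$ and $h=\lceil(j+1)/2\rceil\le j$. Then
\[
h+3M\le2^{\tau_0}+216\tau_0^2\le2^{3\tau_0}.
\]
So Proposition \ref{prop:coeff} applies to the exponent $h+3M$ with $\tau=4\tau_0$. It gives
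\[
f^{h+3M}\notin\langle x_1^n,\dots,x_k^n,2^M\rangle\qquad\text{for }n=\big\lceil\tfrac Nk(h+3M+k)\big\rceil .
\]
By Proposition \ref{prop:nonzero}, the Euler class of $U^{\oplus2h}$ in $E^0(X_n)$ is non-zero. Finally,
\[
2n+k\le\tfrac Nk\big(j+432k^2\tau_0+3k+4\big)\le\tfrac Nk\big(j+500k^2\tau_0\big)\le d,
\]
and Proposition \ref{prop:scheme} applies. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
Take $e$ large, take $m$ and $d$ from Proposition \ref{prop:zero}, and put $j=m+1$. Since $e\le\log_2m$, the hypothesis of Theorem \ref{thm:realize} holds for large $e$. Hence
\[
\Delta(j,k)\ge d+1>\frac{Nm+e}{k}\ge\frac Nk\,j+\frac{\log_2(j-1)}{Ck}-\frac Nk .
\]
As $e\to\infty$ we obtain infinitely many $j$. By \eqref{eq:projection}, the theorem holds with $c_k=1/(2Ck)$. \qed

\subsection{Proof of Theorem \ref{thm:two}}
Put $n=d-j$ and $m=j-1$, so that $\R^d=\R^{n+1}\oplus\R^m$. Write $u=(u',u'')$ accordingly. The hypothesis gives $3(n+1)\le2m$. Decompose $U=\rho\oplus\chi$, where $\rho$ has the coordinates $\{1\},\{2\}$ and $\chi$ has the coordinate $\{1,2\}$. The link between embeddings of $\RP^n$ and equivariant maps on $\St_2(\R^{n+1})$ used below is known; see \cite{GL}.

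\medskip
(a)$\Rightarrow$(b). This is \eqref{eq:projection}.

\medskip
(b)$\Rightarrow$(c). Suppose that $\iota\colon\RP^n\to\R^m$ is an embedding. Then $K(u,v)=\iota[u+v]-\iota[u-v]$ is a nowhere zero equivariant map $\St_2(\R^{n+1})\to\chi^{\oplus m}$. Extend it equivariantly to $\St_2(\R^d)$, allowing zeros. The map $(u,v)\mapsto(u'',v'',K(u,v))\in U^{\oplus m}$ has no zero. By Theorem \ref{thm:realize}, $\Delta(j,2)>d$.

\medskip
(c)$\Rightarrow$(a). Suppose that $\mu_1,\dots,\mu_j$ are mass assignments on $G_2(\R^d)$ without an equipartition. We show that $\RP^n$ embeds in $\R^m$. By Whitney's embedding theorem we may assume that $e:=2n-1-m\ge0$.

Convolve each $\mu_1^L$ with a Gaussian on $L$ of small fixed variance. This creates no equipartition. Indeed, the bisecting lines stay at bounded distance from the origin, so equipartitions for variances tending to zero would accumulate at an equipartition of the original masses. We may thus assume that each $\mu_1^L$ has a positive density.

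Now each direction in $L$ is normal to exactly one bisecting line. Exactly one other line completes this line to an equipartition of $\mu_1^L$. Existence is the ham sandwich theorem, and two such lines would have to cross on both sides of the first. We obtain a continuous involution of the circle of directions. It has no fixed point, so it preserves orientation.

Let $X$ be the compact space of triples $(L,u,v)$, where $u,v$ are unit normals of an equipartition of $\mu_1^L$. Put $w_\pm=(u\pm v)/|u\pm v|$. On each of the two circles in $X$ over a given $L$, the vectors $u$ and $v$ turn in the same sense, so $w_+$ makes one strictly monotone turn. Hence
\[
(L,u,v)\longmapsto\tfrac1{\sqrt2}(w_++w_-,\,w_+-w_-)
\]
is an equivariant homeomorphism $X\to\St_2(\R^d)$. The test maps of $\mu_2,\dots,\mu_j$, formed with these two affine lines, give a nowhere zero section of $U^{\oplus m}$ over $Y=\St_2(\R^d)/G$.

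The submanifold $Y'=\St_2(\R^{n+1})/G$ has dimension $2n-1$. It is the transverse zero set of the section $(u'',v'')$ of $\rho^{\oplus m}$. So inclusion induces a map
\[
\Omega_e(Y';\chi^{\oplus m}-TY')\longrightarrow\Omega_e(Y;U^{\oplus m}-TY)
\]
that takes the zero manifold of $\chi^{\oplus m}$ to that of $U^{\oplus m}$. The latter class is zero. The pair $(Y,Y')$ is $(n-1)$-connected and $n-1\ge e+1$, so the map is injective. Since $2n-1<2m-2$, there is a nowhere zero equivariant map $K\colon\St_2(\R^{n+1})\to\chi^{\oplus m}$.

For distinct points $[p],[q]\in\RP^n$ with unit representatives, the non-zero vector
\[
K\Big(\frac{p+q}{|p+q|},\frac{p-q}{|p-q|}\Big)\in\R^m
\]
does not depend on the representatives, and it changes sign when the points are exchanged. Haefliger's theorem \cite{Haefliger} states that a closed $n$-manifold with such a map on its deleted product embeds smoothly in $\R^m$ if $2m\ge3(n+1)$. This proves the implication.

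\medskip
For large $j$, \eqref{eq:classical} and Theorem \ref{thm:upper} give $j<\Delta(j,2)\le\frac{13}{8}(j-2)$. The formula for $\Delta(j,2)$ follows from the equivalence of (b) and (c) for $d=\Delta(j,2)$ and $d=\Delta(j,2)-1$. \qed

\end{document}
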